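\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[mathcal]{eucal}
\usepackage[colorlinks,breaklinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\dist}{\operatorname{dist}}

\swapnumbers \theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
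\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title[Exotic groups on uniformly convex spaces]
{On exotic groups of isometries of uniformly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glasner and Weiss found a strongly exotic Polish monothetic group which is
representable on a reflexive Banach space. We show that there is such a group
for which the space is {\bf uniformly convex} and obeys the parallelogram law up
to a factor $1+\ep$. In the other direction, we construct reflexively
representable monothetic groups with no nontrivial representation on a
prescribed separable space not containing $\ell_1$. Monothetic groups also
separate the reflexive, Asplund, Rosenthal and general Banach spaces. As a
by-product, expanders of large girth embed coarsely in a uniformly convex space.
\end{abstract}

\maketitle
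\tableofcontents

\section*{Introduction}

Let $B(\Z)$ be the algebra of Fourier-Stieltjes transforms of measures on the
circle and $H(\Z)$ its uniform closure. Rudin \cite{Ru} discovered weakly almost
periodic (WAP) functions outside $H(\Z)$. Glasner and Weiss \cite{GW} proved that
such a function can be {\em recurrent}, that is, the uniform limit of its
translates along a sequence $n_k\to\infty$. Their source was a theorem about
groups: one of the Polish monothetic groups of Banaszczyk \cite{Ba}, which have
no nontrivial representations on Hilbert space, is representable on a reflexive
space.

This theorem involves two Banach spaces, and raises a question about each. How
close to Hilbert space can the space which carries the group be? And which spaces
can take the place of Hilbert space as the one that carries no representation?

We answer both questions. There is a strongly exotic Polish monothetic group
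which, for every $\ep>0$, is representable on a {\em uniformly convex} space
satisfying
\begin{equation}\tag{$J_\ep$}
\|x+y\|^2+\|x-y\|^2\le 2(1+\ep)\big(\|x\|^2+\|y\|^2\big)
\end{equation}
(Theorem \ref{main}). For $\ep=0$ this inequality characterizes Hilbert space.
Accordingly, a recurrent function outside $H(\Z)$ can be a matrix coefficient of
an isometry of such a space (Corollary \ref{rf}). As for the second question,
Hilbert space can be replaced by a separable space $V$, together with all its
subquotients, exactly when $V$ does not contain $\ell_1$ (Corollary \ref{ell1}).
Moreover, for each of the five inclusions
\begin{equation}\label{chain}
\begin{gathered}
\text{Hilbert}\subset\text{uniformly convex}\subset\text{reflexive}\\
\subset\text{Asplund}\subset\text{Rosenthal}\subset\text{Banach}
\end{gathered}
\end{equation}
some Polish monothetic group is representable on a space of the larger class and
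has only trivial representations on the spaces of the smaller one (Theorem
\ref{hier}).

The last three inclusions settle questions raised in \cite{Me3} and \cite{GM3}:
whether a nontrivial abelian group can have only constant WAP functions, whether
Asplund representability implies reflexive representability, and whether every
Polish group is Rosenthal representable. The closest earlier results known to us
are that $c_0$ is not reflexively representable \cite{FG}, and that the
non-abelian group $H_+[0,1]$ is Rosenthal representable but has no nontrivial
reflexive or Asplund representation \cite{Me1}, \cite{GM3}. See also \cite{FGN}.

The spaces of Theorem \ref{main} cannot be classical ones. Their spheres do not
embed uniformly in Hilbert space (Corollary \ref{sphere}), in contrast with
uniformly convex spaces having an unconditional basis \cite{OS}; see
\cite[Chapter 9]{BL} for this problem. The same method embeds expanders of large
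girth coarsely in a uniformly convex space (Theorem \ref{girth}). Expanders with
no such embedding were built by Lafforgue \cite{La} and by Mendel and Naor
\cite{MN}. Whether they can have logarithmic girth is recorded as open in
\cite{Al}, and whether any space of finite cotype can contain expanders is
recorded as open in \cite{BG}.

Our main tool turns kernels which are positive definite only on small sets into a
norm, by letting the kernel vary slowly with the logarithm of the size of the
support. This is inspired by the twisted sums of Kalton and Peck \cite{KP}, and
the proof of convexity adapts Kalton's argument \cite{Ka1} that type $p>1$
implies normability. Locally Hilbertian structures on graphs appear in
\cite{CWY}, and quotients by good codes in \cite{KN}. In the later sections we
use the quotients by discrete subgroups of \cite{Ba} and \cite{GW}, the stability
arguments of \cite{KM}, \cite{Ra} and \cite{Ka2}, and the tree spaces and
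boundedness method of Szlenk \cite{Sz} and Bourgain \cite{Bo}.

\section{Some preliminaries on representations and functions}

Banach spaces are real, a complex space being regarded as a real one. A space is
{\em Asplund} if its separable subspaces have separable duals, and
{\em Rosenthal} if it contains no copy of $\ell_1$.

\begin{defns}
\begin{enumerate}
\item A {\em representation} of a topological group $P$ on $V$ is a continuous
homomorphism $\pi$ into the group $\Iso(V)$ of linear isometries, with the strong
operator topology. Its {\em matrix coefficients} are the functions
$p\mapsto\langle\pi(p)v,\xi\rangle$. If some $\pi$ is a topological embedding,
$P$ is {\em representable} on $V$.
\item $P$ is {\em strongly exotic} if every weakly continuous homomorphism from
$P$ to the invertible operators of a Hilbert space is trivial.
\item A {\em norm} on an abelian group is an even subadditive function with
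values in $[0,\infty]$ which vanishes exactly at $0$.
\end{enumerate}
\end{defns}

\begin{lem}\label{uc}
Let $V$ satisfy $(J_\ep)$ with $0<\ep<1$. Then $V$ has an equivalent uniformly
convex norm which is $\Iso(V)$-invariant and satisfies $(J_{2\ep})$.
\end{lem}

\begin{proof}
For $x,y$ in the unit ball, $\min\|x\pm y\|^2\le2(1+\ep)<4$. So $V$ is uniformly
non-square, and by James \cite{Ja} and Enflo \cite{En} it has an equivalent
uniformly convex norm $|\cdot|$. This norm can be chosen invariant
\cite[Proposition 2.3]{BFGM}. Take $(\|x\|^2+t|x|^2)^{1/2}$ with $t>0$ small.
\end{proof}

For a bounded real function $f$ on a countable abelian group $A$, let $X_f$ be
the pointwise closure of the set of its translates. It is compact and metrizable.
The function $f$ is
\begin{itemize}
\item {\em WAP} if $\lim_l\lim_i f(x_i+y_l)=\lim_i\lim_l f(x_i+y_l)$ whenever
both exist;
\item {\em Asplund} if $X_f$ is separable in the supremum norm;
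\item {\em tame} if every sequence in $A$ has a subsequence $(y_l)$ such that
$g(y_l)$ converges for every $g\in X_f$.
\end{itemize}
These three classes are increasing, and each is a uniformly closed translation
invariant algebra; see \cite{GM1}, \cite{GM3}.

\begin{thm}[\cite{Me2}, \cite{GM1}, \cite{GM2}]\label{coef}
Give $\Z$ the topology of a norm. A bounded uniformly continuous function on $\Z$
is WAP, Asplund or tame iff it is a matrix coefficient of a representation of
this topological group on a reflexive, Asplund or Rosenthal space respectively.
\end{thm}

When $A=\Z$ we write $S$ for the shift on $X_f$, and $E(X_f)$ for the enveloping
semigroup, the pointwise closure of $\{S^n\}$. Its elements commute with $S$ and
are $1$-Lipschitz for the supremum norm. If $f$ is WAP then $E(X_f)$ is
commutative (see \cite[Section 1]{GW}).

\section{Locally positive kernels and uniformly convex norms}

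A {\em kernel} on a set $I$ is a real symmetric function $K$ on $I\times I$. For
a finitely supported $x:I\to\R$ put $K[x]=\sum K(a,a')x(a)x(a')$. Call $x$
{\em $N$-sparse} if its support has at most $N$ points. We write $K\ge_N0$ if
$K[x]\ge0$ for all $N$-sparse $x$, and $K>_N0$ if there is $c>0$ with
$K[x]\ge c\|x\|_2^2$ for all such $x$. Throughout, $N_k=2^{k+2}$.

\begin{defn}
Let $\la>1$. A sequence of kernels $(K_k)_{k\ge0}$ is {\em $\la$-slow} if
$\la K_{k+1}-K_k\ge_{N_k}0$ and $\la K_k-K_{k+1}\ge_{N_k}0$ for every $k$.
\end{defn}

Positive combinations of these two inequalities give $K_k\ge_{N_k}0$ and
$K_{k+1}\ge_{N_k}0$. No $K_k$ is required to be positive definite on all of $I$.

\begin{prop}\label{norm}
For every $\ep>0$ there are $\la>1$ and $C$ with the following property. For each
$\la$-slow sequence $(K_k)$ on a set $I$ there is a seminorm on $c_{00}(I)$ which
satisfies $(J_\ep)$, is invariant under the permutations of $I$ preserving all
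the $K_k$, and has
\begin{equation}\label{two}
C^{-1}K_0[x]\le\|x\|^2\le K_0[x]\qquad\text{for $2$-sparse }x.
\end{equation}
\end{prop}

\begin{proof}
1.\ Put $Q_k=\la^{2k}K_k$ and $\beta=\la^{3/2}$. On $N_k$-sparse vectors
\begin{equation}\label{Q}
0\le\la Q_k\le Q_{k+1}\le\beta^2Q_k .
\end{equation}
Define $q\ge0$ by
$$
q(x)^2=\inf\Big\{\sum_{k\ge0}Q_k[x_k]:\ x=\sum_{k\ge0}x_k,\
x_k\text{ is $2^{k+1}$-sparse}\Big\},
$$
the sums being finite. Then $q$ is finite, absolutely homogeneous and invariant.

Given such decompositions of $x$ and $y$, we decompose $x\pm y$ by placing
$x_k\pm y_k$ at level $k+1$. The form $Q_{k+1}$ is positive semidefinite on the
union of the supports of $x_k$ and $y_k$. Its triangle inequality and
parallelogram identity, together with (\ref{Q}), give
\begin{gather}
q(x+y)\le\beta\,(q(x)+q(y)),\label{tri}\\
q(x+y)^2+q(x-y)^2\le2\beta^2\,(q(x)^2+q(y)^2).\label{par}
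\end{gather}

2.\ Let $x$ be $2$-sparse. Clearly $q(x)^2\le K_0[x]$. For a decomposition of $x$
put $z_k=x-\sum_{j<k}x_j$. This vector is $2^{k+1}$-sparse, it vanishes for large
$k$, and $z_k=x_k+z_{k+1}$. These three vectors are supported in one set of at
most $N_k$ points, so
$$
Q_k[z_k]^{1/2}\le Q_k[x_k]^{1/2}+\la^{-1/2}Q_{k+1}[z_{k+1}]^{1/2}.
$$
Hence $K_0[x]^{1/2}\le\sum_k\la^{-k/2}Q_k[x_k]^{1/2}$, and by Cauchy-Schwarz
$K_0[x]\le\frac{\la}{\la-1}\,q(x)^2$.

3.\ Let $B=\{q\le1\}$. We claim that $q\le M(\la)$ on the convex hull of $B$,
where $M(\la)\to1$ as $\la\to1$. Iterating (\ref{tri}) shows that
$q(\sum_{i\ge1}w_i)\le\sum_i\beta^iq(w_i)$, and that an average of $2^l$ elements
of $B$ has $q\le\beta^l$. Iterating (\ref{par}) shows that for independent random
signs
$$
\mathbb{E}\,q\Big(\sum_{i=1}^{2^j}\pm w_i\Big)^2\le\beta^{2j}\sum_iq(w_i)^2 .
$$
Let $A_j$ be the average of $2^j$ elements of $B$. Arrange them in pairs and
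apply the last inequality to the $2^{j-1}$ half-differences, which have
$q\le\beta$. We find that one element can be selected from each pair so that the
average $A_{j-1}$ of the selected ones satisfies
$q(A_j-A_{j-1})\le\beta^j2^{-(j-1)/2}$. Halving repeatedly, we get for
$m\ge l\ge1$
$$
q(A_m)\le\beta^{l+1}+\sum_{j>l}\beta^{2j}\,2^{-(j-1)/2}.
$$
The right side is as close to $1$ as we wish if we take first $l$ large and then
$\la$ near $1$. A general convex combination of elements of $B$ is such an
average $A_m$ (with repetitions) plus a combination of the same elements with
arbitrarily small coefficients. By (\ref{tri}) this costs one more factor
$\beta$, and the claim follows.

4.\ Let $\|x\|=\inf\{\sum q(w_i):x=\sum w_i\}$. This is an invariant seminorm,
and $\|x\|\le q(x)\le M(\la)\|x\|$ by step 3. Choose $\la$ with
$\beta^2M(\la)^2\le1+\ep$. Then (\ref{par}) gives $(J_\ep)$ and step 2 gives
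(\ref{two}).
\end{proof}

Our slow sequences will be averages of kernels of the form $\rho^{d(a,a')}$. Let
$\Pcal_N$ be the set of real polynomials $p=\sum c_jz^j$ with $c_0=1$,
$\sum|c_j|\le N$ and $p\ge0$ on $[0,1]$. For a signed measure $\nu$ on $[0,1]$
put $\check\nu(t)=\int\rho^t\,d\nu(\rho)$, and write $\nu>_N0$ if
$c=\inf_{p\in\Pcal_N}\int p\,d\nu$ is positive.

If an integer valued metric $d$ embeds isometrically in $\ell_1$, then $\rho^d$
is positive semidefinite for $0\le\rho\le1$, by Schoenberg's theorem. So for an
$N$-sparse $x$ with $\|x\|_2=1$ the polynomial $\rho\mapsto\rho^d[x]$ belongs to
$\Pcal_N$. Hence
\begin{equation}\label{mom}
\sum\check\nu(d(a,a'))\,x(a)x(a')\ge c\,\|x\|_2^2\qquad
\text{for $N$-sparse }x,
\end{equation}
with the same $c$ for all such metrics.

\begin{lem}\label{poly}
Let $0<r_1<1$ and $\eta>0$. There are $0<\Delta<1$ and $C$ such that
$$
\int_r^{r'}p\le CN^\eta\int_0^rp
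$$
whenever $p\in\Pcal_N$ and $0<r\le r'\le\min\{r_1,(1+\Delta)r\}$. Moreover
$\inf_{p\in\Pcal_N}\int_0^rp>0$.
\end{lem}

\begin{proof}
Let $D$ be the least integer with $Nr_1^D\le\frac14$, and let $\tilde p$ be the
part of $p$ of degree at most $D$. Then $|p-\tilde p|\le\frac14$ on $[0,r_1]$,
and $m=\max_{[0,r]}|\tilde p|\ge1$. We use the inequalities of Markov and
Chebyshev \cite[Section 5.1]{BE}. The first gives $|\tilde p'|\le2D^2m/r$ on
$[0,r]$. So $|\tilde p|\ge m/2$, and hence $p\ge m/4$, on a subinterval of length
$r/(4D^2)$. Thus $\int_0^rp\ge mr/(16D^2)$. The second gives
$|\tilde p|\le m\,T_D(1+2\Delta)\le me^{2D\sqrt\Delta}$ on $[r,r']$, where $T_D$
is the Chebyshev polynomial. The ratio of the two integrals is therefore at most
$32D^2e^{2D\sqrt\Delta}$. As $D\le1+\log(4N)/\log(1/r_1)$, a small $\Delta$ will
do.
\end{proof}

\begin{lem}\label{meas}
Let $\la>1$, $\ep>0$, $0<r_0<1$ and an integer $b\ge0$ be given. There are
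$b'>b$, $r_1<1$ and positive measures $\mu_b,\dots,\mu_{b'}$ on $[0,r_1]$, of
mass at most $1$, such that:
\begin{enumerate}
\item $\mu_b$ is a probability measure and $\check\mu_b(1)>1-\ep$;
\item $\mu_{b'}$ is supported in $[0,r_0]$;
\item $\mu_k>_N0$ for all $k$ and $N$;
\item $\la\mu_{k+1}-\mu_k>_{N_k}0$ and $\la\mu_k-\mu_{k+1}>_{N_k}0$ for
$b\le k<b'$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $r_1>r_0$ close to $1$, and a measure $\mu_b$ as in (1) whose density on
$[0,r_1]$ lies between two positive constants. Fix $\kappa$ and $\eta>0$ with
$2^\eta<\kappa<\la$, and take $\Delta$ from Lemma \ref{poly}. We shrink the
support from $[0,r_1]$ to $[0,r_0]$ in finitely many stages, each passing from
$[0,r']$ to $[0,r]$ with $r'\le(1+\Delta)r$.

Suppose a stage starts with $\mu_k=\mu'+\mu''$, where $\mu'$ and $\mu''$ are the
restrictions of $\mu_b$ to $[0,r]$ and $(r,r']$. By Lemma \ref{poly} there is
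$C'$ with $\int p\,d\mu''\le C'N^\eta\int p\,d\mu'$ for all $N$ and
$p\in\Pcal_N$. Since $2^\eta<\kappa$, there is $J$ with
$\kappa^{-J}C'N_{k+J}^\eta\le\kappa-1$. Put
$$
\mu_{k+i}=\mu'+\kappa^{-i}\mu''\quad(0\le i\le J),\qquad\mu_{k+J+1}=\mu'.
$$
At every index $k$ we then have
$\int p\,d\mu_{k+1}\le\int p\,d\mu_k\le\kappa\int p\,d\mu_{k+1}$ for
$p\in\Pcal_{N_k}$. The last assertion of Lemma \ref{poly} gives (3), and (4)
follows since $\kappa<\la$.
\end{proof}

\section{A strongly exotic monothetic group on a uniformly convex space}

In this section an even function $\vp$ on an abelian group is identified with the
kernel $\vp(a-a')$, and $|y|$ is the $\ell_1$-norm of
$y=(y_0,\dots,y_n)\in\Z^{n+1}$.

\begin{lem}\label{rand}
There is $\ga>0$ such that for all large $n$, with $M=\lceil e^{n/50}\rceil$,
there is $s=(s_0,\dots,s_n)\in\{1,\dots,M\}^{n+1}$ satisfying:
\begin{enumerate}
\item $|y\cdot s|>\sqrt M$ whenever $0<|y|\le2\ga n$;
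\item $\frac1n\sum_{i=1}^n\cos(2\pi s_i\theta)\le\frac12$ whenever
$\frac1n\le\theta\le1-\frac1n$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the $s_i$ independently and uniformly. A fixed $y\ne0$ violates (1) with
probability at most $3/\sqrt M\le3e^{-n/100}$. The number of $y$ with
$|y|\le2\ga n$ is at most $\ga^{-2\ga n}\big(\frac{1+\ga}{1-\ga}\big)^{n+1}$,
which is below $e^{n/200}$ for small $\ga$ and large $n$.

For fixed $\theta$ the average in (2) has expectation at most $n/(2M)\le0.1$. By
Hoeffding's inequality it exceeds $0.4$ with probability at most $e^{-0.045n}$.
It is $2\pi M$-Lipschitz in $\theta$, so it suffices to bound it by $0.4$ at
$100M$ equally spaced points. Thus both conditions hold with probability tending
to $1$.
\end{proof}

Fix such an $s$ for each large $n$ and put $R=\ga n$. Define $r_0<\frac12$ by
$(2r_0)^\ga=\frac1{10}$. Let $\vp$ be an even function on $\Z$ supported in
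$[-L,L]$, and $\nu$ a signed measure on $[0,r_1]$, $r_1<1$. Define functions on
$\Z\times\Z^{n+1}$ and on $\Z$ by
\begin{gather*}
\tilde\vp(u,y)=\tfrac12\big(\vp(u)+\vp(u+y_0)\big)\,\check\nu(|y|),\\
E_n(\vp,\nu)=\sum_{|y|\le R}\ \sum_{u\in\Z}\tilde\vp(u,y)\,\delta_{u+y\cdot s}.
\end{gather*}
The function $E_n(\vp,\nu)$ is even, finitely supported, and bilinear in
$(\vp,\nu)$. Only terms with $|u|\le L+R$ contribute. So, by Lemma
\ref{rand}(1), for large $n$
\begin{equation}\label{val}
E_n(\vp,\nu)(u+y\cdot s)=\tilde\vp(u,y)\qquad
\text{if }|u|\le\tfrac12\sqrt M,\ |y|\le R .
\end{equation}

\begin{lem}\label{ext}
\begin{enumerate}
\item If $\vp>_N0$ and $\nu>_N0$, then $E_n(\vp,\nu)>_N0$ for all large $n$.
\item If the Fourier transform $\hat\vp$ is strictly positive and $\nu\ne0$ is a
positive measure on $[0,r_0]$, then $E_n(\vp,\nu)$ has strictly positive Fourier
transform for all large $n$.
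\end{enumerate}
\end{lem}

\begin{proof}
1.\ Let $c_1,c_2$ be the constants for $\vp$ and $\nu$. Consider at most $N$
distinct points $(u_a,y_a)$. In the order of symmetric matrices,
$(\vp(u_a-u_{a'}))\ge c_1(1_{u_a=u_{a'}})$, and by (\ref{mom})
$(\check\nu(|y_a-y_{a'}|))\ge c_2(1_{y_a=y_{a'}})$. By Schur's product theorem
their entrywise product dominates $c_1c_2$ times the identity. The same holds
with $u+y_0$ in place of $u$. Hence $\tilde\vp>_N0$ with constant $c_1c_2$, for
every $n$.

Write $E=E_n(\vp,\nu)$ and let $x$ be $N$-sparse on $\Z$. Join two points $a,a'$
of its support if $a-a'=u+y\cdot s$ with $|u|\le L+R$ and $|y|\le R/N$. If they
are not joined, then $|E(a-a')|\le\|\vp\|_\infty\|\nu\|r_1^{R/N}$ by (\ref{val}).
Following a spanning tree, write the points of each connected component as
$a=u_a+y_a\cdot s$, so that within the component
$$
|u_a-u_{a'}|\le N(L+R)\le\tfrac12\sqrt M,\qquad|y_a-y_{a'}|\le R .
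$$
By (\ref{val}), $E(a-a')=\tilde\vp(u_a-u_{a'},y_a-y_{a'})$ on each component.
Therefore
$$
E[x]\ge\big(c_1c_2-N\|\vp\|_\infty\|\nu\|r_1^{R/N}\big)\|x\|_2^2,
$$
and the coefficient is positive for large $n$.

2.\ We have $\hat E(\theta)=\frac12\hat\vp(\theta)(\Psi(s)+\Psi(s'))$, where
$s'=(s_0-1,s_1,\dots,s_n)$ and
$$
\Psi(s)=\int\sum_{|y|\le R}\rho^{|y|}e^{2\pi i\theta\,y\cdot s}\,d\nu(\rho).
$$
The sum over all $y$ is a product of Poisson kernels and is at least
$3^{-(n+1)}$. The omitted terms contribute at most
$(2r_0)^R\sum_y2^{-|y|}=10^{-n}3^{n+1}$, which is smaller for large $n$.
\end{proof}

\begin{thm}\label{main}
There is a nontrivial Polish group $P$, with a homomorphism $\Z\to P$ of dense
range, such that:
\begin{enumerate}
\item for every $\ep>0$, $P$ is representable on a separable uniformly convex
Banach space satisfying $(J_\ep)$;
\item if $f\in\ell_\infty(\Z)$ comes from a continuous function on $P$, then
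$\dist(f,H(\Z))=\dist(f,\C)$;
\item $P$ is strongly exotic.
\end{enumerate}
\end{thm}

\begin{proof}
1.\ We construct a sequence of kernels by induction. Before stage $j\ge1$ we have
even finitely supported functions $\vp_0,\dots,\vp_b:\Z\to[0,1]$ and numbers
$\la_k>1$ such that $\vp_0(0)=1$, $\hat\vp_b>0$, and for $k<b$
\begin{equation}\label{ind}
\la_k\vp_{k+1}-\vp_k>_{N_k}0,\qquad\la_k\vp_k-\vp_{k+1}>_{N_k}0 .
\end{equation}
We start with $b=0$ and $\vp_0=\delta_0$. At stage $j$ apply Lemma \ref{meas}
with $\la=1+1/j$, $\ep=j^{-4}$ and the present $b$ and $r_0$. Put $\la_k=1+1/j$
for $b\le k<b'$, and define new functions
$$
\vp'_k=E_n(\vp_k,\mu_b)\quad(k\le b),\qquad
\vp'_k=E_n(\vp_b,\mu_k)\quad(b\le k\le b').
$$
Note that $\hat\vp_b>0$ implies $\vp_b>_N0$ for all $N$. By bilinearity, Lemma
\ref{ext} and (\ref{val}), the new functions satisfy all the inductive hypotheses
once $n=n_j$ is large. We also require $R\ge j$, and that
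$[-\frac12\sqrt M,\frac12\sqrt M]$ contain $[-j,j]$ and the supports of the old
functions. On this interval $\vp_k'=\vp_k$ for $k\le b$, by (\ref{val}).

Thus each value of each function eventually stabilizes, and nonzero values never
change. From now on $\vp_k$ denotes the pointwise limit. The limits satisfy
(\ref{ind}) with $\ge_{N_k}$ for all $k$, and $\la_k\to1$.

2.\ Let $\vp=\vp_0$, so that $\vp(0)=1$ and $\vp(1)=0$. Let $s$ and $\mu=\mu_b$
be those of stage $j$. By (\ref{val}),
\begin{gather}
\vp(s_i)=\check\mu(1)>1-j^{-4}\qquad(1\le i\le n_j),\label{small}\\
\vp(ms_0)=\vp(m-ms_0)=\tfrac12(1+\vp(m))\,\check\mu(|m|)\qquad(|m|\le j).
\label{half}
\end{gather}
By Jensen's inequality $\check\mu(|m|)\ge(1-j^{-4})^{|m|}$, which tends to $1$ as
$j\to\infty$. So (\ref{half}) shows that if $1-\vp(m)<t$, then $m$ is a sum of
two integers at which $1-\vp<t/2$. By induction,
\begin{equation}\label{bdd}
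\text{every integer is a sum of $2^i$ integers at which $1-\vp<2^{1-i}$.}
\end{equation}

3.\ Given $0<\ep<1$, take $\la$ from Proposition \ref{norm} for $\ep/2$. For
large $b$ the sequence $(\vp_{b+k})_{k\ge0}$ is $\la$-slow. Let $V$ be the
Hausdorff completion of $c_{00}(\Z)$ in the resulting seminorm, renormed as in
Lemma \ref{uc}. Let $U\in\Iso(V)$ be the translation by $1$, and $v=\delta_0$. On
$2$-sparse vectors the forms $\vp_b$ and $\vp_0$ are comparable, by (\ref{ind}).
So (\ref{two}) gives, up to constants independent of $m$,
\begin{equation}\label{top}
\|U^mv-v\|^2\asymp1-\vp(m).
\end{equation}
Hence the invariant pseudometric $\|U^mv-U^{m'}v\|$ defines a group topology on
$\Z$ which does not depend on $\ep$. Let $P$ be its Hausdorff completion. It is
Polish, and it is nontrivial because $\vp(1)=0$. The vectors $U^mv$ span a dense
subspace of $V$, so $m\mapsto U^m$ extends to a representation $\pi$ of $P$. This
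is an embedding, since $\|\pi(p)v-\pi(p')v\|$ is the metric of $P$. We have
proved (1).

4.\ With $s$ and $n=n_j$ of stage $j$, let $\nu_j$ be the $j$-th convolution
power of
$$
\tfrac12\delta_0+\frac1{4n}\sum_{i=1}^n(\delta_{s_i}+\delta_{-s_i}).
$$
By (\ref{small}) and (\ref{top}), $\nu_j$ is supported within distance
$O(j\cdot j^{-2})$ of $0$ in $P$. By Lemma \ref{rand}(2),
$0\le\hat\nu_j(\theta)\le(3/4)^j$ for each $\theta\in(0,1)$ and all large $j$.
Let $f$ be as in (2), and let $h=\hat\sigma\in B(\Z)$. For each $a\in\Z$ we have
$(\nu_j*f)(a)\to f(a)$ by continuity, and $(\nu_j*h)(a)\to\sigma(\{0\})$ by
dominated convergence. Hence $\|f-\sigma(\{0\})\|_\infty\le\|f-h\|_\infty$, which
proves (2).

5.\ Let $\pi$ be a weakly continuous homomorphism from $P$ to the invertible
operators of a Hilbert space. As $P$ is metrizable, the uniform boundedness
principle shows that $\pi$ is bounded near $0$. By (\ref{bdd}) it is bounded on
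$\Z$, so $\pi(1)$ is similar to a unitary operator, by Sz.-Nagy's theorem. Its
matrix coefficients thus lie in $B(\Z)$, and by (2) they are constant. So $\pi$
is trivial.
\end{proof}

\begin{cor}\label{rf}
For every $\ep>0$ there is a recurrent function $f\notin H(\Z)$ of the form
$f(n)=\langle U^nv,\xi\rangle$, where $U$ is an invertible isometry of a
uniformly convex space satisfying $(J_\ep)$.
\end{cor}

\begin{proof}
Take $U,v$ as above and $\xi$ with $\langle Uv-v,\xi\rangle\ne0$. Then $f$ is not
constant, so $f\notin H(\Z)$. The integers $s_1$ of the successive stages tend to
infinity in $\Z$ and to $0$ in $P$, so $f$ is recurrent.
\end{proof}

\begin{cor}\label{sphere}
The unit spheres of the spaces in Theorem \ref{main} do not embed uniformly in
Hilbert space.
\end{cor}

\begin{proof}
We use the averaging argument of \cite{AMM}. Normalize $v$, and suppose $\Phi$ is
a uniform embedding of the sphere. Let $\psi(m)$ be an invariant mean, over
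$a\in\Z$, of $\exp(-\|\Phi(U^{a+m}v)-\Phi(U^av)\|^2)$. Then $\psi$ is positive
definite and continuous at $0$ for the topology of $P$, so it extends
continuously to $P$. Since $\psi(1)<1=\psi(0)$, this contradicts Theorem
\ref{main}(2).
\end{proof}

\section{Expanders in a uniformly convex space}

\begin{thm}\label{girth}
Let $(G_n,d)$ be finite connected graphs of bounded degree. Suppose that for each
$t$ and all large $n$, every subset of $G_n$ of diameter at most $t$ embeds
isometrically in $\ell_1$; this holds if the girth of $G_n$ tends to infinity.
Then for every $\ep>0$ there are a uniformly convex space $V$ satisfying
$(J_\ep)$, a function $\omega$ tending to infinity, and maps $u_n:G_n\to V$ with
$$
\omega(d(a,a'))\le\|u_n(a)-u_n(a')\|\le d(a,a').
$$
\end{thm}

\begin{proof}
We may assume $\ep<1$. Take $\la$ and $C$ from Proposition \ref{norm} for
$\ep/2$, and let $d_0$ bound the degrees. Fix $j\ge1$ and apply Lemma \ref{meas}
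with $b=0$, $r_0=1/(3d_0)$ and $4^{-j}$ in place of $\ep$. On $G_n$ put
$K_k=\check\mu_{\min\{k,b'\}}\circ d$.

We claim that $(K_k)$ is $\la$-slow for all $n$ beyond some $n_j$. The kernel
$K_{b'}$ is diagonally dominant, hence positive semidefinite, which disposes of
$k\ge b'$. Let $\nu$ be one of the finitely many measures in Lemma \ref{meas}(4),
with its $N$ and its constant $c$. Choose $t$ with $N\|\nu\|r_1^t<c$. Given an
$N$-sparse $x$, join the points of its support which are at distance at most $t$.
The components have diameter at most $Nt$, so for large $n$ (\ref{mom}) applies
to each of them. The remaining terms of $(\check\nu\circ d)[x]$ contribute at
most $N\|\nu\|r_1^t\|x\|_2^2$. This proves the claim.

For $n\ge n_j$ Proposition \ref{norm} gives a space $V_{j,n}$ and a map
$u_{j,n}(a)=\delta_a$. By (\ref{two}), $\|u_{j,n}(a)-u_{j,n}(a')\|^2$ is at most
$2\cdot4^{-j}$ for adjacent vertices. It is at least $1/C$ when $d(a,a')\ge t_j$,
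where $\check\mu_0(t_j)\le\frac12$. For $n<n_j$ put $u_{j,n}=0$, and enlarge
$t_j$ so that it exceeds the diameters of these graphs. Choose base points
$o_n\in G_n$, and let $u_n=(u_{j,n}-u_{j,n}(o_n))_j$, with values in the
$\ell_2$-sum of all the $V_{j,n}$. This sum satisfies $(J_{\ep/2})$, the maps are
$1$-Lipschitz, and $\|u_n(a)-u_n(a')\|^2\ge C^{-1}\#\{j:t_j\le d(a,a')\}$. Apply
Lemma \ref{uc} and rescale.
\end{proof}

In particular no sequence of superexpanders has unbounded girth. Since expanders
do not embed coarsely in the uniformly curved spaces of Pisier \cite{Pi}, it also
follows that a superreflexive space need not be uniformly curved.

\section{WAP, Asplund and tame norms on $\Z$}

Let $\Ccal$ be the class of WAP, of Asplund or of tame functions. We say that a
norm on a countable abelian group is {\em in $\Ccal$} if $e^{-\|\cdot\|}$ is. The
composition of the norm with any continuous real function on $[0,\infty]$ is then
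in $\Ccal$. The maximum of two such norms, on the direct sum of the two groups,
is again in $\Ccal$.

\begin{lem}\label{sum}
If the norms $\|\cdot\|_j$ on $A_j$ are in $\Ccal$, then so is the norm
$\|x\|=\sum_j\|x_j\|_j$ on $A=\bigoplus_jA_j$.
\end{lem}

\begin{proof}
Put $F_j=e^{-\|\cdot\|_j}$ and $F=e^{-\|\cdot\|}$, and let
$G=\lim_iF(x^i+\cdot)\in X_F$. Passing to a subsequence, assume that
$F_j(x^i_j+\cdot)\to G_j$ and $\prod_{j>J}F_j(x^i_j)\to c_J$ for all $j$ and $J$.
We claim that $G$ is the uniform limit of the functions
$$
G^J(y)=c_J\prod_{j\le J}G_j(y_j)\prod_{j>J}F_j(y_j).
$$
If all $c_J$ vanish then $G=G^J=0$. Otherwise
$t_J=\sum_{j>J}\lim_i\|x^i_j\|_j$ tends to $0$. Applying the triangle inequality
in the finitely many coordinates $j>J$ with $y_j\ne0$, we get
$G^J\le G\le e^{2t_J}G^J$. This proves the claim.

The Asplund case follows at once. In the tame case, given a sequence in $A$,
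choose a subsequence $(y^l)$ along which $G_j(y^l_j)$ converges for all $j$ and
all $G_j\in X_{F_j}$, and $\prod_{j>J}F_j(y^l_j)$ converges to some $c'_J$ for
all $J$. Then $G(y^l)$ converges for every $G\in X_F$. In the WAP case, along
subsequences for which all the limits exist,
$$
\lim_l\lim_iF(x^i+y^l)=\lim_Jc_Jc'_J\prod_{j\le J}\lim_l\lim_iF_j(x^i_j+y^l_j),
$$
and the right side is unchanged when the two sequences are interchanged.
\end{proof}

Suppose now that we are given countable sets $I_j$, constants $B_j$ and
homomorphisms $\psi_j:A_j\to\Z\oplus\Z^{(I_j)}$ with the following property.
\begin{quote}
$(*)$\ If $0<\|x\|_j<6$, then all the coordinates of $\psi_j(x)$ have modulus at
most $B_j$, and its component in $\Z^{(I_j)}$ is not zero.
\end{quote}
Enumerate the disjoint union of the $I_j$ as $i_1,i_2,\dots$. Let $B(m)$ be the
largest $B_j$ such that $I_j$ meets $\{i_1,\dots,i_m\}$, and choose positive
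integers $w_m>B(m)(m+w_1+\dots+w_{m-1})$. Let $h_j:\Z\oplus\Z^{(I_j)}\to\Z$ be
the identity on the first summand and send the basis vector indexed by $i_m$ to
$w_m$. Put $h(x)=\sum_jh_j\psi_j(x_j)$ for $x\in A$. Looking at the last index
$i_m$ which occurs, we see that $h(x)\ne0$ whenever $0<\|x\|<6$. Consequently
$$
\ell(n)=\min\big\{1,\ \inf\{\|x\|:h(x)=n\}\big\}
$$
is a norm on $\Z$, and
\begin{equation}\label{loc}
\ell(h(x))=\min\{1,\|x\|\}\qquad\text{if }\|x\|<5 .
\end{equation}
The completion $P_\ell$ of $(\Z,\ell)$ is a nontrivial Polish monothetic group.

\begin{lem}\label{quot}
If all the norms $\|\cdot\|_j$ are in $\Ccal$, then so is $f=1-\ell$, and
$P_\ell$ is representable on a reflexive, Asplund or Rosenthal space
respectively.
\end{lem}

\begin{proof}
By Lemma \ref{sum}, $\Phi=(1-\|\cdot\|)_+$ is in $\Ccal$. By (\ref{loc}),
$f(h(x))=\Phi(x)$ for $\|x\|<5$. Write $O_t=\{x\in A:\|x\|<t\}$, and note that
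$f$ vanishes off $h(O_1)$.

1.\ For the WAP case suppose that $\lim_l\lim_if(m_i+n_l)>0$. After discarding
finitely many terms and translating so that $n_1=0$, we have $m_i=h(x^i)$ and
$n_l=h(y^l)$ with $x^i\in O_1$ and $y^l\in O_2$. Then
$f(m_i+n_l)=\Phi(x^i+y^l)$, so the two iterated limits agree when they exist. By
symmetry this suffices.

2.\ Every nonzero element of $X_f$ is a translate of some $g$ with $g(0)>0$. Such
a $g$ is a limit of functions $f(h(x^i)+\cdot)$ with $x^i\in O_1$. So it vanishes
off $h(O_2)$, and $g\circ h$ agrees on $O_2$ with an element of $X_\Phi$. This
gives the Asplund case.

3.\ For the tame case take a sequence $(n_l)$. By Ramsey's theorem we may assume
that either none or all of its differences lie in $h(O_2)$. In the first case
each $g\in X_f$ is nonzero at no more than one $n_l$. In the second, after a
translation, $n_l=h(y^l)$ with $y^l\in O_2$, and we may assume that $G(y^l)$
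converges for all $G\in X_\Phi$. If $g\in X_f$ is nonzero at some $n_l$, then
$g=\lim_if(h(x^i)+\cdot)$ with $x^i\in O_3$. So there is $G\in X_\Phi$ with
$g(n_l)=G(y^l)$ for all $l$, and $g(n_l)$ converges.

4.\ By Theorem \ref{coef}, $f(n)=\langle\pi(n)v,\xi\rangle$ for a representation
$\pi$ of $(\Z,\ell)$ on a space of the required kind. It extends to $P_\ell$, and
it is an embedding since $\ell(p)\le\|\xi\|\,\|\pi(p)v-v\|$.
\end{proof}

\section{Monothetic groups with few tame functions}

\begin{prop}\label{IP}
Let $f$ be a tame function on $\Z$, $(a_n)$ a sequence of integers and $K\ge1$.
Let $\Sigma$ be the set of finite sums of terms $a_n$ with distinct indices. Then
the closures of $f(\Sigma)$ and $f(\Sigma+\{Ka_n:n\in\N\})$ intersect.
\end{prop}

\begin{proof}
By tameness we may pass to a subsequence such that $S^{ka_n}\to p_k$ pointwise on
$X_f$, for $0\le k\le K$.

1.\ Let $r\in E(X_f)$ and $y\in X_f$. Put $u=rp_1$ and suppose that $ur=r$ and
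$uy=y$. We claim that for $1\le k\le K$
\begin{equation}\label{id}
rp_ky=rp_1p_{k-1}y .
\end{equation}
Call the two sides $z$ and $z'$; both are fixed by $u$. If $z\ne z'$, choose open
neighborhoods $W,W'$ of them with disjoint closures. Let
$Z=\{S^my:S^mz\in W,\ S^mz'\in W'\}$. Let $O_N$ be the open set of those $x$ for
which $S^{(k-1)a_n}x\in W$ and $S^{(k-1)a_{n'}}x\in W'$ for some $n,n'\ge N$. It
suffices to show that $O_N\cap Z$ is dense in $\ol Z$ for every $N$. For then
Baire's theorem gives a point $x$ at which $S^{(k-1)a_n}x$ diverges, which is
absurd.

Let $O$ be an open set meeting $Z$. Translating $y,z,z'$ simultaneously, we may
assume $y\in O$. Approximating $r$, choose $l$ with
$$
S^lp_1y\in O,\qquad S^lp_1z,\ S^lp_ky\in W,\qquad
S^lp_1z',\ S^lp_1p_{k-1}y\in W'.
$$
For large $n\ge N$ the point $x=S^{l+a_n}y$ lies in $O\cap Z$, and
$$
S^{(k-1)a_n}x=S^lS^{ka_n}y\in W,\qquad p_{k-1}x=S^lS^{a_n}p_{k-1}y\in W'.
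$$
Thus $x\in O_N$, and (\ref{id}) is proved.

2.\ Let $\Sigma_m\subset\Sigma$ consist of the nonempty sums with all indices at
least $m$. Then $\Scal=\bigcap_m\ol{\{S^a:a\in\Sigma_m\}}$ is a compact
subsemigroup of $E(X_f)$ containing $p_1$. Its smallest ideal $\Kcal$ is the
union of the minimal left ideals and also of the minimal right ideals, and a
minimal left ideal meets a minimal right ideal in a group
\cite[Chapters 1 and 2]{HS}. Fix $t\in\Kcal$ and put $y=tf$. We show that
(\ref{id}) holds for every $r\in\Kcal$.

The sets $L=\Scal r$ and $Lp_1$ are minimal left ideals. Let $u$ be the identity
of the group $t\Scal\cap Lp_1$. Since $t\in t\Scal=u\Scal$, we have $uy=y$. Write
$u=r'p_1$ with $r'\in L$, and put $r''=ur'\in L$. Then $r''p_1=u$ and $ur''=r''$,
so (\ref{id}) holds for $r''$. As $r\in L=\Scal r''$, it holds for $r$.

3.\ Since $\Kcal p_1\subset\Kcal$, we can iterate (\ref{id}) and obtain
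$tp_Ktf=tp_1^Ktf$. Evaluate at $0$. The right side lies in $\ol{f(\Sigma)}$. The
left side is an iterated limit of values $f(a+Ka_n+a')$ with $a+a'\in\Sigma$.
\end{proof}

Let $D=\N^{<\N}$. For a tree $\tau\subset D$ and $x\in\Z^{(D)}$ put
$$
|x|_\tau=\max\Big\{\sum_{t\in T}|x_t|:\ T\subset D,\
T\cap\tau\text{ is an antichain}\Big\}.
$$
We apply the construction of the preceding section with $I_j=D$ and
\begin{gather*}
A_j=\Z^{(D)}\oplus\Z^{(D)},\qquad
\|(x,x')\|_j=\tfrac1j\big(|x|_\tau+\|x'\|_1\big),\\
\psi_j(x,x')=\Big(-\sum_tx'_t,\ x+6jx'\Big).
\end{gather*}
If $\|(x,x')\|_j<6$ then $\|x\|_\infty<6j$, so $x+6jx'=0$ forces $x=x'=0$. Thus
$(*)$ holds, with constants $B_j$ independent of $\tau$. We obtain a norm
$\ell_\tau$ on $\Z$, with completion $P_\tau$, from a homomorphism $h$ which does
not depend on $\tau$.

\begin{thm}\label{tree}
\begin{enumerate}
\item If $\tau$ has an infinite branch, every $\ell_\tau$-continuous tame
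function on $\Z$ is constant. So $P_\tau$ has no nontrivial representation on a
Rosenthal space.
\item If $\tau$ is well founded, $P_\tau$ is reflexively representable.
\end{enumerate}
\end{thm}

\begin{proof}
1.\ Fix $j$, and let $a_n$ be the image under $h_j$ of the basis vector indexed
by the $n$-th node of the branch. Then $\ell_\tau\le1/j$ on $\Sigma$, and
$\ell_\tau(6ja_n-1)\le1/j$. Let $f$ be tame and continuous. By Proposition
\ref{IP} with $K=6j$, the closures of the images under $f$ of the balls of radius
$2/j$ about $0$ and $1$ intersect. Letting $j\to\infty$ we get $f(0)=f(1)$. The
same applies to the translates of $f$.

2.\ The absolute value on $\Z$ is a WAP norm. For $x$ supported in $\tau$, the
norm $|x|_\tau$ is the maximum of $|x_\emptyset|$ and the sum of the
corresponding norms of the subtrees above the successors of the root. By Lemma
\ref{sum} and induction on the rank of $\tau$, this norm is WAP. Lemma \ref{sum}
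also takes care of the coordinates outside $\tau$ and of $x'$. Now apply Lemma
\ref{quot}.
\end{proof}

\begin{thm}\label{anal}
Let $\Fcal$ be a set of tame functions which is analytic in $\R^\Z$. There is a
well founded tree $\tau$ such that every $\ell_\tau$-continuous function in the
uniform closure of $\Fcal$ is constant. In particular $1-\ell_\tau$ is a
recurrent WAP function outside this closure.
\end{thm}

\begin{proof}
The uniform closure is again an analytic set of tame functions, so we may assume
it equals $\Fcal$. Each map $\tau\mapsto\ell_\tau(n)$ is Borel. Hence the set of
trees $\tau$ for which some nonconstant $f\in\Fcal$ is $\ell_\tau$-continuous is
analytic. By Theorem \ref{tree}(1) it consists of well founded trees. The set of
all well founded trees is not analytic \cite[27.1]{Ke}, so one of them is
omitted. The function $1-\ell_\tau$ is WAP by Lemma \ref{quot}. It is recurrent
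because $\ell_\tau$ takes arbitrarily small positive values.
\end{proof}

\begin{cor}\label{ell1}
For a separable Banach space $V$ the following are equivalent.
\begin{enumerate}
\item $V$ does not contain $\ell_1$.
\item Some nontrivial reflexively representable Polish monothetic group has no
nontrivial continuous uniformly bounded linear action on any quotient of a closed
subspace of $V$.
\end{enumerate}
\end{cor}

\begin{proof}
Assume (1). Let $\Fcal$ be the set of functions $f$ for which there are bounded
sequences $v_n\in V$ and $\xi_m\in V^*$ with $f(m+n)=\langle v_n,\xi_m\rangle$
for all $m,n\in\Z$. This set is analytic, the balls of $V^*$ being weak$^*$
compact and metrizable. Every $g\in X_f$ has the form
$g(n)=\langle v_n,\xi\rangle$, so $f$ is tame by Rosenthal's $\ell_1$ theorem.
Lifting vectors and extending functionals, we see that $\Fcal$ contains the
matrix coefficients of all bounded actions of $\Z$ on subquotients of $V$. Now
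Theorems \ref{anal} and \ref{tree}(2) give (2).

If $V$ contains $\ell_1$, every separable Banach space is isomorphic to a
subquotient of $V$. As every Polish group is representable on some separable
Banach space, (2) fails.
\end{proof}

\begin{cor}\label{super}
Some nontrivial reflexively representable Polish monothetic group has no
nontrivial representation on any uniformly convex space.
\end{cor}

\begin{proof}
A function $f$ is a matrix coefficient of an invertible isometry of a uniformly
convex space iff there is a translation invariant uniformly convex seminorm on
$\Q^{(\Z)}$ with $|\sum x_nf(n)|\le\|x\|$ for all $x$. This is a Borel condition
on the pair consisting of $f$ and the seminorm. So these functions form an
analytic set of tame functions, and Theorem \ref{anal} applies.
\end{proof}

\section{The remaining steps of the hierarchy}

\begin{thm}\label{order}
There are nontrivial Polish monothetic groups $P_\N$ and $P_\Q$ such that:
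\begin{enumerate}
\item $P_\N$ is Asplund representable, and its continuous WAP functions are
constant;
\item $P_\Q$ is Rosenthal representable, and its continuous Asplund functions are
constant.
\end{enumerate}
\end{thm}

\begin{proof}
1.\ Let $L$ be $\N$ or $\Q$. Fix $j$ and put $k=36j^2$. In the free abelian group
with basis $g$ and $e_{i,t}$ ($1\le i\le k$, $t\in\Q$), consider the elements
$$
\sum_{i=1}^ke_{i,t_i}\quad(t_1<\dots<t_k),\qquad
g+\sum_{i=1}^ke_{i,t_i}\quad(t_1>\dots>t_k).
$$
Let $\|\cdot\|_j$ be $1/j$ times the word length with respect to these elements,
with the value $\infty$ off the subgroup they generate. Restrict it to
$A_j=\Z g\oplus\Z^{(I_j)}$, where $I_j=\{1,\dots,k\}\times L$, and let $\psi_j$
be the identity.

To verify $(*)$ we must show that $\|mg\|_j\ge6$ for $m\ne0$. In a word
representing $mg$, the coefficients of the decreasing tuples add up to $m$. So
for each $i$, some decreasing tuple of the word shares its $i$-th entry with some
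increasing tuple of the word. A decreasing and an increasing tuple agree in at
most one place. Hence the length of the word is at least $\sqrt k=6j$. We thus
obtain a norm $\ell$ on $\Z$, and we let $P_L$ be its completion.

2.\ We show that $\|\cdot\|_j$ is tame, and that it is Asplund if $L=\N$.
Representability then follows from Lemma \ref{quot}. By uniform approximation it
suffices to treat $\Phi=(C-\|\cdot\|_j)_+$ for each $C>0$. Call the sum of the
moduli of the coordinates of an element its {\em size}. The function $\Phi$ is
supported on elements of bounded size, and on the larger group it is invariant
under the order automorphisms of $\Q$.

If the sizes of $x^l$ tend to infinity, then $\Phi(x^l+\cdot)\to0$ and
$G(x^l)\to0$ for all $G\in X_\Phi$. Otherwise, along a subsequence,
$x^l=mg+\sum_{p=1}^r\pm e_{i_p,t^l_p}$, where $m$, $r$, the signs, the $i_p$ and
the order type of $(t^l_1,\dots,t^l_r)$ are fixed, and each $t^l_p$ is monotone
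in $l$. Then $\Phi(x^l+y)$ vanishes unless the size of $y$ is below a fixed
bound. It depends on $l$ only through the position of the $t^l_p$ relative to the
rationals occurring in $y$. So it changes its value, as $l$ grows, a number of
times bounded independently of $y$. The same is then true of $G(x^l)$ for each
$G\in X_\Phi$, and $\Phi$ is tame. If $L=\N$, the limit of $\Phi(x^l+\cdot)$ is
determined by the fixed data and the limits of the $t^l_p$ in
$\N\cup\{\infty\}$. So $X_\Phi$ is countable.

3.\ Let $f$ be bounded and $\ell$-continuous on $\Z$. Put $a_{i,t}=h_j(e_{i,t})$.
Let $Y_j$ and $Y_j'$ be the closures of the images under $f$ of the closed balls
of radius $1/j$ about $0$ and $-1$. Then $f(\sum_ia_{i,t_i})$ lies in $Y_j$ for
increasing tuples and in $Y'_j$ for decreasing ones. It is enough to show that
$Y_j$ meets $Y'_j$ for every $j$. For then $f(0)=f(-1)$, and the same holds for
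the translates of $f$.

Let $L=\N$ and let $f$ be WAP. Take a cluster point $p_i\in E(X_f)$ of
$S^{a_{i,t}}$ as $t\to\infty$. Then $(p_1\cdots p_kf)(0)\in Y_j$ and
$(p_k\cdots p_1f)(0)\in Y_j'$. These numbers are equal since $E(X_f)$ is
commutative.

Let $L=\Q$ and let $f$ be Asplund. For real $\xi$ take a cluster point
$p_{i,\xi}\in E(X_f)$ of $S^{a_{i,t}}$ as $t\to\xi$. Fix $\eta>0$, and put
$f_0=f$ and $T_0=\R$. By the norm separability of $X_f$ we can choose
successively $f_i\in X_f$ and uncountable sets $T_i\subset T_{i-1}$ with
$\|p_{i,\xi}f_{i-1}-f_i\|_\infty\le\eta$ for $\xi\in T_i$. Then
$$
\|p_{k,\xi_k}\cdots p_{1,\xi_1}f-f_k\|_\infty\le k\eta\qquad
(\xi_1,\dots,\xi_k\in T_k).
$$
Taking the $\xi_i$ first increasing and then decreasing, we see that $f_k(0)$ is
within $k\eta$ of both compact sets $Y_j$ and $Y_j'$. Now let $\eta\to0$.
\end{proof}

\begin{thm}\label{hier}
For each of the five inclusions in (\ref{chain}) there is a nontrivial Polish
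monothetic group which is representable on a space of the larger class and has no
nontrivial representation on any space of the smaller class.
\end{thm}

\begin{proof}
In order, use Theorem \ref{main}, Corollary \ref{super}, the two parts of Theorem
\ref{order}, and Theorem \ref{tree}(1), together with Theorem \ref{coef}.
\end{proof}

\section{Some open problems}

\begin{prob}
By Kwapie\'n's theorem, a space on which an exotic group is representable cannot
have both type $2$ and cotype $2$. Can it have one of the two? Can its modulus of
convexity, or of smoothness, be of power type $2$?
\end{prob}

\begin{prob}
Is the group $\ell_4/\Gamma$ of \cite{GW} itself representable on a uniformly
convex space?
\end{prob}

\end{document}
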